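# The cluster modular group of the Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cluster modular group of $\mathrm{Gr}(k,n)$ for all $3\le k\le n-3$. It is generated by the cyclic shift, the twist and Fraser's braid symmetries, and we give a presentation. This settles a conjecture of Fraser. We also compute the derived Picard group of the tensor product of two path algebras of type $A$.

## 1. Introduction

Keller–Yang [KY] and Wu [W] showed that mutations, including certain mutations at frozen vertices, lift to derived equivalences. Grassmannians are the guiding example in [W]. Such results construct symmetries but leave open what the whole symmetry group is. We determine it for the Grassmannian, both for the cluster algebra and for its graded categorification.

Put $l=n-k$ and $d=\gcd(k,n)$. We assume $3\le k\le l$, since $\mathrm{Gr}(k,n)\cong \mathrm{Gr}(l,n)$ and the case $k=2$ is classical.

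The *cluster modular group* $\Gamma$ consists of the permutations of the mutable cluster variables of $\mathrm{Gr}(k,n)$ that send clusters to clusters, commute with mutation and preserve the mutable quivers. Allowing reversal of the quivers only adds a reflection and gives $\Gamma\rtimes\mathbb Z/2$.

Write a point of the Grassmannian as a sequence of vectors $v_j\in\mathbb C^k$ with $v_{j+n}=(-1)^{k-1}v_j$. Up to frozen factors, pullback along each of the following maps is an element of $\Gamma$.

* The *cyclic shift* $\rho$ replaces $v_j$ by $v_{j+1}$.
* The *twist* $\tau$ replaces $v_j$ by $\pm v_{j+1}\wedge\dots\wedge v_{j+k-1}$ [MS].
* For $d\ge2$ and $i\in\mathbb Z/d$, Fraser's map $\sigma_i$ replaces $(v_j,v_{j+1})$ by $(v_{j+1},w_j)$ for every $j\equiv i \pmod d$. Here $v_{j+1}\wedge w_j=v_j\wedge v_{j+1}$ and $w_j\in\mathrm{span}(v_{j+2},\dots,v_{j+k})$.

Fraser [F] proved that $\rho$ and the $\sigma_i$ satisfy the relations of the annular (extended affine) braid group on $d$ strands, and that $\rho=\sigma_1\cdots\sigma_{k-1}$ in $\Gamma$ when $k\mid n$. He conjectured that there are no further symmetries and no unexpected relations [F, Conjecture 8.2].

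Let $\mathbf B$ be

* the annular braid group on $d$ strands, if $k\nmid n$;
* the Artin braid group on $k$ strands, if $k\mid n$ and $n>2k$;
* the spherical braid group on $k$ strands, if $n=2k$.

In the last two cases $\rho\in\mathbf B$ means $\sigma_1\cdots\sigma_{k-1}$.

Let $\mathcal O$ be the sphere with $d$ punctures and two cone points of orders $k/d$ and $l/d$. A cone point of order one is an unmarked point. Mapping classes preserve orientation and may permute punctures or boundary circles, which are not fixed pointwise. It is classical [FM, KP] that
$$\mathrm{Mod}(\mathcal O)\cong \mathbf B/\langle\rho^d\rangle .\tag{1}$$

**Theorem A.** *The elements $\rho,\tau,\sigma_i$ generate $\Gamma$, and*
$$\Gamma\;\cong\;\big(\mathbf B\times\langle\tau\rangle\big)\big/\big(\rho^n=1,\ \tau^2=\rho^k\big).$$
*The twist has order $2n/d$, and $\Gamma/\langle\tau\rangle\cong\mathrm{Mod}(\mathcal O)$.*

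In particular:

1. If $k$ and $n$ are coprime, then $\Gamma$ is cyclic of order $2n$.
2. The kernel of the braid group action $\mathbf B\to\Gamma$ is generated by $\rho^n$, and its image has index two.
3. By Fraser's quasi-isomorphism [F], the case $n=rk$ gives the cluster modular group of configurations of $2r$ decorated flags for $\mathrm{SL}_k$. Fock and Goncharov [FG] posed the problem of determining such groups.

For the second theorem, let $\Lambda=\mathbb CA_{k-1}\otimes\mathbb CA_{l-1}$, with linearly oriented quivers. Let $\mathrm{DPic}(\Lambda)$ be its derived Picard group, and let $\nu$ be the Serre functor composed with $[-2]$. Let $\Sigma$ be the Milnor fibre of $x^k-y^l$, with periodic monodromy $h$; a combinatorial definition is given in §3. Write $\mathrm{Cent}(h)$ for the centralizer of $h$ in $\mathrm{Mod}(\Sigma)$.

**Theorem B.** *There are isomorphisms*
$$\mathrm{DPic}(\Lambda)/\langle[1]\rangle\cong\mathrm{Cent}(h),\qquad \mathrm{DPic}(\Lambda)/\langle\nu\rangle\cong\Gamma .$$

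**Previous results.** The group $\Gamma$ was known for $\mathrm{Gr}(3,6)$, $\mathrm{Gr}(3,7)$ and $\mathrm{Gr}(3,8)$ [ASS], and for $\mathrm{Gr}(3,9)$ and $\mathrm{Gr}(4,8)$ [F, KG]. These are exactly the cases of finite mutation type. In the same five cases $\mathrm{DPic}(\Lambda)$ follows from [MY, LM]. Casals–Gao [CG] and Hughes [H] realized Fraser's symmetries by Legendrian loops. Casals [C] recovered the homological monodromy of a plane curve singularity from the quiver mutation class of a malleable divide. To my knowledge, both theorems are new outside the five cases above.

**Method.** We realize $D^b(\Lambda)$ by matrix factorizations and reduce them modulo $xy$. This turns exceptional objects into simple closed curves on $\Sigma$. The key point is that every autoequivalence preserves the resulting intersection pairing (Proposition 2.3), which forces it to act by a mapping class.

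The dictionary between objects and curves follows ideas of [HKK, Z]. The passage from autoequivalences to mapping classes has precedents in [O, AS]. The graded lifting argument of §5 is modelled on [AO]. The idea of realizing the $\sigma_i$ by autoequivalences is due to Fraser and Keller. We prove the versions we need.

## 2. Matrix factorizations

Let $S=\mathbb C[x,y]$, $f=x^k-y^l$, $t=xy$ and $R=S/(f)$. These rings are graded by
$$L=(\mathbb Z\vec x\oplus\mathbb Z\vec y)/(k\vec x-l\vec y).$$
Put $\vec c=k\vec x$ and $\vec t=\vec x+\vec y$. Then
$$G:=L/\mathbb Z\vec c=\mathbb Z/k\times\mathbb Z/l,\qquad L/\mathbb Z\vec t=\mathbb Z/n\quad(\vec x\mapsto1).$$

Let $\mathcal D$ be the homotopy category of finite rank $L$-graded matrix factorizations of $f$. An object is a free module with even and odd generators and an odd operator $\delta$ satisfying $\delta^2=f$. Taking the cokernel of $\delta$ from the odd to the even part identifies $\mathcal D$ with the stable category of graded Cohen–Macaulay $R$-modules.

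The functor $\langle u\rangle$ raises degrees by $u\in L$. For $G$-graded factorizations, $H(X,Y)$ denotes the total cohomology of the complex of maps preserving the $G$-degree. For $X,Y\in\mathcal D$ we have
$$H(X,Y)=\bigoplus_m\mathrm{Hom}(X,Y[m]).$$

We use two standard facts [FU, HIMO].

* We have $[2]=\langle-\vec c\,\rangle$, and $\langle\vec t\,\rangle[2]$ is a Serre functor.
* The sum $T$ of the ideals $T_{ij}=(x^i,y^j)\subset R$, for $0<i<k$ and $0<j<l$, is a tilting object with endomorphism algebra $\Lambda$.

Thus $\mathcal D\simeq D^b(\Lambda)$. The quiver of $\Lambda$ is a rectangular grid, and its relations say that all squares commute. By an *autoequivalence* we mean an element of $\mathrm{DPic}(\Lambda)$. The $\langle u\rangle$ are dg functors, so they are autoequivalences in this sense.

**Lemma 2.1.** *An autoequivalence that sends each $T_{ij}$ to a shift of itself is a shift.*

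*Proof.* The shifts agree because the grid is connected. After shifting, the functor comes from an algebra automorphism fixing the vertices. This rescales the arrows compatibly with the commutativity relations. It is inner, because the grid with its squares filled in is simply connected. ∎

In particular $\nu=\langle\vec t\,\rangle$ in $\mathrm{DPic}(\Lambda)$. This element is central.

### Rectangles

A *chord* $\{a,b\}\subset\mathbb Z/k$, with $a\neq b$, determines a $\mathbb Z/k$-graded factorization $(x^p,x^{k-p})$ of $x^k$ with generators in degrees $a$ and $b$. It is unique up to parity.

**Lemma 2.2.** *For chords $\alpha,\beta$, the space $H(\alpha,\beta)$ is one-dimensional in the following cases and zero otherwise.*

* *(a) $\alpha=\beta$. It is spanned by the identity.*
* *(b) $\alpha=\{a,b\}$ and $\beta=\{a,b'\}$, with $a,b',b$ distinct and in this cyclic order. Modulo $x$, a spanning map identifies the two generators of degree $a$ and kills the other generator.*
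* *(c) The chords cross. A spanning map vanishes modulo $x$.*

*Proof.* Consider uniserial graded $\mathbb C[x]/(x^k)$-modules supported in degrees $[a,b)$ and $[a',b')$. There is a stably nonzero map from the first to the second exactly when $a'\le a<b'\le b<a'+k$ for suitable integer representatives. It is $x^{a-a'}$ on generators and $x^{b-b'}$ on relations. Consider both parities of the target. ∎

A *rectangle* is an object $\alpha\otimes\beta\in\mathcal D$, where $\alpha$ is a chord for $x^k$ and $\beta$ is a chord for $-y^l$. It is determined up to shift, and
$$H(\alpha\otimes\beta,\alpha'\otimes\beta')=H(\alpha,\alpha')\otimes H(\beta,\beta').\tag{2}$$
Hence rectangles are *exceptional*, meaning $H(X,X)=\mathbb C$. For example, $T_{ij}=\{0,i\}\otimes\{0,j\}$.

Exceptional objects $X,Y$ are *orthogonal* if $\dim H(X,Y)+\dim H(Y,X)$ is $0$, and *adjacent* if it is $1$. In the adjacent case, let $X\#Y$ be the cone of the nonzero map, defined up to shift. The pair generates a copy of $D^b(\mathbb CA_2)$. So $X\#Y$ is exceptional, and any two of $X,Y,X\#Y$ are adjacent and have the third as their cone.

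Short exact sequences of uniserial modules give, for distinct $a,b,c$,
$$(\{a,b\}\otimes\beta)\,\#\,(\{b,c\}\otimes\beta)=\{a,c\}\otimes\beta,\tag{3}$$
and likewise in the second factor.

For $u=(i,j)\in G$, the *box* $B_u$ is $\{i,i+1\}\otimes\{j,j+1\}$. By (2), distinct boxes $B_u,B_v$ are adjacent if $v-u\in\pm\{\vec x,\vec y,\vec t\,\}$, and orthogonal otherwise. The boxes with $0\le i\le k-2$ and $0\le j\le l-2$ form the *board*.

Let $\mathcal E$ be the closure of the board under isomorphism, shifts and $\#$. By (3), $\mathcal E$ contains every rectangle. It is therefore stable under all $\langle u\rangle$.

### Rank one modules

Let $I\subset\mathbb Z/n$ be a $k$-subset that is not a cyclic interval. A *rim* of $I$ is a closed path $(u_j)_{j\in\mathbb Z/n}$ in $L$ such that $u_j$ maps to $j\in\mathbb Z/n$, and $u_j-u_{j-1}$ equals $\vec x$ for $j\in I$ and $-\vec y$ for $j\notin I$. A corner $u_j$ is a *peak* if $j\notin I$ and $j+1\in I$. It is a *valley* if $j\in I$ and $j+1\notin I$.

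The *rank one module* of the rim is free over $\mathbb C[t]$ on elements $m_j$ of degree $u_j$. The action is given by $xm_{j-1}=m_j$ for $j\in I$, by $xm_{j-1}=tm_j$ for $j\notin I$, and by $y=t/x$. These are graded lifts of the modules $M_I$ of [JKS]. Rectangles are the rank one modules with four corners.

### An invariant pairing

Let $\bar X$ be the reduction of $X$ to a factorization over $\bar S=S/(t)$, and put
$$\iota(X,Y)=\dim H(\bar X,\bar Y)=\dim H\big(X,\ \mathrm{cone}(\nu Y\xrightarrow{\,t\,}Y)\big).$$
Serre duality gives $\mathrm{Hom}(X,\nu Y[m])\cong\mathrm{Hom}(Y,X[2-m])^*$. The long exact sequence then shows that $\iota(X,X)=2$ for exceptional $X$. It also shows that $\iota=1$ on adjacent pairs and $\iota=0$ on orthogonal pairs.

**Proposition 2.3.** *For every autoequivalence $F$ we have $\iota(FX,FY)=\iota(X,Y)$.*

*Proof.* Write $D$ for the linear dual. Multiplication by $t$ is a morphism of dg functors, so it defines a map $s\colon D\Lambda[-2]\to\Lambda$ in the derived category of bimodules. Conjugation by $F$ fixes $\Lambda$ and $D\Lambda$ up to isomorphism. It suffices to show that $\mathrm{Ext}^2_{\Lambda^e}(D\Lambda,\Lambda)$ is one-dimensional, since conjugation then fixes the cone of $s$ up to isomorphism.

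Let $A$ be the algebra of upper triangular $m\times m$ matrices, with $m\ge2$. The trace pairing gives an exact sequence $0\to\mathrm{rad}A\to M_m(\mathbb C)\to DA\to0$, and $M_m(\mathbb C)=Ae_m\otimes e_1A$. Resolving $\mathrm{rad}A$ gives the projective bimodule resolution
$$0\to\bigoplus_{i=1}^{m-2}Ae_i\otimes e_{i+2}A\to\bigoplus_{i=1}^{m-1}Ae_i\otimes e_{i+1}A\to Ae_m\otimes e_1A\to DA\to0 .$$
Applying $\mathrm{Hom}_{A^e}(-,A)$ gives the complex $0\to\mathbb C^{m-1}\to\mathbb C^{m-2}$ in degrees $0,1,2$, whose last map takes successive differences. So $\mathrm{Ext}^*_{A^e}(DA,A)$ is one-dimensional and lies in degree $1$. The Künneth formula finishes the proof. ∎

## 3. Curves

Let $K$ be the complete bipartite graph whose vertices are the rows $u+\mathbb Z\vec x$ and the columns $u+\mathbb Z\vec y$ of $G$. For each $u\in G$ there is an edge $e_u$, directed from the row of $u$ to its column. Order the edges counterclockwise by $u\mapsto u+\vec x$ at rows and by $u\mapsto u+\vec y$ at columns.

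Let $\Sigma$ be the oriented surface obtained by thickening this ribbon graph. The group $G$ acts on it by translations, and $h$ is translation by $\vec t$. Curves are considered up to free homotopy and are represented by closed non-backtracking walks in $K$.

Given a primitive closed walk $w$ and $J\in\mathrm{GL}_r(\mathbb C)$, define a $G$-graded factorization $P(w,J)$ over $\bar S$ as follows.

* Each passage along an edge $e_u$ contributes $r$ generators of degree $u$. They are odd for $e_u$ and even for $e_u^{-1}$.
* Each passage through a row joins two consecutive sets of generators by the corresponding chord for $x^k$. Each passage through a column does the same for $-y^l$.
* In one of these chords, the two maps are multiplied by $J$ and $J^{-1}$.

Since $xy=0$ in $\bar S$, we have $\delta^2=f$.

**Lemma 3.1.** *For $X\in\mathcal D$, the factorization $\bar X$ is homotopy equivalent to a direct sum of factorizations $P(w,J)$.*

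*Proof.* Choose $X$ with $\delta\equiv0$ modulo $(x,y)$. Let $M$ be its cokernel and $\bar M=M/tM$. Over $\bar S$, write $\delta=\delta_x+\delta_y$, with entries in $x\mathbb C[x]$ and $y\mathbb C[y]$. Then $\delta\delta_x=x^k$ and $\delta\delta_y=-y^l$. So $\bar M$ is a finite-dimensional graded module over the string algebra $\mathbb C[x,y]/(xy,x^k,y^l)$. It is therefore a sum of string and band modules [BR].

Since $x$ is injective on $M$, we have $\ker x=\mathrm{im}\,y$ on $\bar M$. Thus $\mathrm{rk}\,x+\mathrm{rk}\,y=\dim$ on each summand. On a string module this sum is $\dim-1$, so only bands occur.

A band module has generators $a_j$, indexed cyclically, and relations $x^{p_j}a_j=y^{q_j}a_{j+1}$ with $0<p_j<k$ and $0<q_j<l$. One relation is twisted by an invertible matrix. This is the cokernel of some $P(w,J)$; a proper power of a walk can be absorbed into $J$.

Finally, $f$ is a non-zero-divisor in $\bar S$. So the odd-to-even part of $\delta$ is the minimal free resolution of $\bar M$ over $\bar S$, and it determines the other part. Hence $\bar X$ decomposes as $\bar M$ does. ∎

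Let $\mathrm{int}(w,w')$ be the geometric intersection number. For $w'=w^{\pm1}$, this is twice the minimal number of self-crossings.

**Lemma 3.2.** *We have*
$$\dim H\big(P(w,J),P(w',J')\big)=rr'\,\mathrm{int}(w,w')+2\varepsilon$$
*for an integer $\varepsilon\ge0$. If $w'\ne w^{\pm1}$, then $\varepsilon=0$. If $(w',J')=(w,J)$, then $\varepsilon\ge r$.*

*Proof.* Use the exact sequence $0\to\bar S\to\mathbb C[x]\oplus\mathbb C[y]\to\mathbb C\to0$. Both differentials vanish modulo $(x,y)$. So the required dimension is $\dim\ker\Phi+\dim\mathrm{coker}\,\Phi$ for the reduction map
$$\Phi\colon H_x\oplus H_y\to V.$$
Here $H_x$ is the sum of the spaces of Lemma 2.2 over pairs of passages of $w,w'$ through the same row, and $H_y$ is the analogue for columns. The space $V$ has one summand $\mathbb C$ for each pair of passages along the same edge. Everything is tensored with $\mathrm{Hom}(\mathbb C^r,\mathbb C^{r'})$.

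By Lemma 2.2, $\Phi$ is a direct sum over the maximal segments along which the walks run together, in either relative direction. There are three kinds.

*A single vertex.* It contributes $rr'$ if the two chords cross, and $0$ otherwise.

*A non-closed segment with $m\ge1$ edges.* At its two ends, put $\epsilon_j=1$ if case (b) of Lemma 2.2 holds, and $\epsilon_j=0$ otherwise. Thus $\epsilon_j=1$ means that, looking outwards, $w'$ leaves to the right of $w$. The walks cross along the segment exactly when $\epsilon_1=\epsilon_2$. This part of $\Phi$ maps $m-1+\epsilon_1+\epsilon_2$ blocks to $m$ blocks. It is bidiagonal with invertible entries, so it has maximal rank. It contributes $rr'|\epsilon_1+\epsilon_2-1|$, which is $rr'$ for a crossing and $0$ otherwise.

*A closed segment.* This occurs only if $w'=w^{\pm1}$. Its matrix is square, so it contributes twice the dimension $\varepsilon$ of its kernel. For $(w',J')=(w,J)$, the kernel is the commutant of $J$, which has dimension at least $r$.

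Crossing segments correspond to pairs of lifts to the universal cover with linked ends, up to deck transformations. Their number is $\mathrm{int}(w,w')$. ∎

**Proposition 3.3.** *If $X$ is exceptional, then $\bar X\simeq P(\gamma_X,J)$ for an oriented simple closed curve $\gamma_X$ and a scalar $J$. Moreover:*

1. *If $X,Y$ are exceptional and $\iota(X,Y)\le1$, then $\mathrm{int}(\gamma_X,\gamma_Y)=\iota(X,Y)$.*
2. *There is an isomorphism $K_0(\mathcal D)\cong H_1(\Sigma;\mathbb Z)$ sending $[X]$ to $[\gamma_X]$. Autoequivalences preserve the intersection form.*
3. *If $X,Y$ are adjacent, then $\gamma_{X\#Y}$ lies in the one-holed torus spanned by $\gamma_X$ and $\gamma_Y$. It is the unique simple closed curve there with its homology class.*
4. *If $\gamma_X$ is the walk through the corners of a rim, then $X$ is a shift of the rank one module of that rim.*

*Proof.* Since $\iota(X,X)=2$, Lemmas 3.1 and 3.2 allow only one summand, with $r=1$ and no self-crossing. Lemma 3.2 also gives part 1.

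For part 2, the coefficient of $e_u$ in $[\gamma_X]$ is the number of odd generators of degree $u$ minus the number of even ones. This expression is homotopy invariant and additive on triangles. It sends the basis $[T_{ij}]$ to the fundamental cycles of the spanning tree $\{e_{(i,0)},e_{(0,j)}\}$, so it defines an isomorphism.

The curves of two distinct $T_{ij}$ share one segment, which they traverse in the same direction. They cross exactly when there is a nonzero map between the objects. In that case $\epsilon_1=\epsilon_2=1$ for the pair (source, target), so the sign of the crossing is always the same. The intersection form is therefore the antisymmetrized Euler form, up to a global sign.

For part 3, let $z$ be the boundary of the torus. By Lemma 3.2, $H(P(z,1),-)$ vanishes on $\bar X$ and $\bar Y$, and hence on the cone. So $\gamma_{X\#Y}$ misses $z$. It meets $\gamma_X$ by part 1, so it lies in the torus. Nonseparating simple closed curves in a one-holed torus are determined by their homology classes.

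For part 4, let $M$ be the cokernel of a minimal representative of $X$. The band $M/tM$ is supported on the rim, after translation by a multiple of $\vec c$. So $M$ is free over $\mathbb C[t]$ on elements $m_j$ of degrees $u_j$. For degree reasons, $xm_{j-1}$ equals $c_jm_j$ or $c_jtm_j$, according as $j\in I$ or not. The relation $x^n=t^l$ gives $\prod c_j=1$, so rescaling the $m_j$ makes all $c_j=1$. ∎

The shift $[1]$ reverses $\gamma_X$, and $\langle u\rangle$ translates it by $u$. In particular $\gamma_{\nu X}=h\gamma_X$. The curve of a rectangle is the $4$-cycle through its corners, and the curves of the board form a basis of $H_1(\Sigma)$.

## 4. From autoequivalences to mapping classes

**Lemma 4.1.** *Let $Z$ be a compact connected surface with boundary, and let $Y$ be a compact connected subsurface of its interior. Suppose that $H_1(Y;\mathbb Q)\to H_1(Z;\mathbb Q)$ is onto. After adding all complementary discs to $Y$, its complement is a collar of $\partial Z$.*

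*Proof.* With the discs added, $\chi(Y)\ge\chi(Z)$. Surjectivity gives the reverse inequality. So all complementary components are annuli. By surjectivity, none has both boundary circles on $Y$. ∎

By (2), the three rectangles $B_0\#B_{\vec x}$, $B_0\#B_{\vec y}$ and $B_{\vec t}$ are pairwise orthogonal, and each is adjacent to $B_0$. We call these four objects the *star*.

**Lemma 4.2.** *A mapping class that fixes each unoriented curve of the board is trivial.*

*Proof.* It preserves the intersection form, and the adjacency graph of the board is connected. So it acts on homology by $\pm1$. By Proposition 3.3(3), it fixes the four curves of the star.

The curves of the board fill $\Sigma$ by Lemma 4.1. Hence the mapping class has finite order and is represented by an isometry of some hyperbolic metric [FM]. This isometry fixes the three crossing points on the geodesic $\gamma_{B_0}$, so it fixes that geodesic pointwise. As it preserves orientation, it is the identity. ∎

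**Proposition 4.3.** *For every autoequivalence $F$ there is a unique $\phi_F\in\mathrm{Mod}(\Sigma)$ such that, as unoriented curves,*
$$\gamma_{FX}=\phi_F(\gamma_X)\qquad\text{for all }X\in\mathcal E.$$
*It commutes with $h$. If $\phi_F=1$, then $F$ is a shift.*

*Proof.* Let $\lambda$ be a Young diagram in the board, based at $B_0$ and containing the $2\times2$ block. Let $Z_\lambda\subset\Sigma$ be the thickening of the spanning tree together with the edges $e_{u+\vec t}$ for $B_u\in\lambda$. The boxes of $\lambda$ give a basis of $H_1(Z_\lambda)$.

After replacing $F$ by $F[1]$ if necessary, we construct by induction orientation-preserving embeddings $\phi$ of $Z_\lambda$ in the interior of $\Sigma$ such that
$$\phi(\gamma_B)=\gamma_{FB}\quad\text{as oriented curves, for all }B\in\lambda.\tag{4}$$
Then $\phi$ agrees with $F$ on homology. By Proposition 3.3(3), property (4) passes from two adjacent objects to their cone.

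*The $2\times2$ block.* By Lemma 4.1, $Z_\lambda$ is a regular neighbourhood of the four curves of the star. By Propositions 2.3 and 3.3(1), the curves of their images under $F$ have the same pattern: one central curve, crossed once by each of three disjoint curves.

Orient the new central curve so that the three crossings occur in the same cyclic order as before. This gives an orientation-preserving homeomorphism between the regular neighbourhoods that matches the four curves. Replacing $F$ by $F[1]$ if necessary, it matches the orientations of the central curves. It then matches the other three orientations by Proposition 3.3(2). Taking cones gives (4).

*Adding a box.* Suppose $\phi$ is defined on $Z=Z_\lambda$, and add the box $C=B_u$, where $u=(i,j)$. This attaches one band to $Z$. The curve $\gamma_C$ consists of the core of the band and an arc $\alpha\subset Z$. Choose a box $A\in\lambda$ and a family $\mathcal F$ as follows.

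* If $j=0$, let $A=B_{u-\vec x}$, and let $\mathcal F$ consist of the other boxes of $\lambda$. The case $i=0$ is symmetric.
* If $i,j\ge1$, let $A=B_{u-\vec t}$. Let $\mathcal F$ consist of $D_1=A\#B_{u-\vec y}$, $D_2=A\#B_{u-\vec x}$, and all boxes of $\lambda$ other than $A$, $B_{u-\vec x}$ and $B_{u-\vec y}$.

By (2), $C$ is adjacent to $A$ and orthogonal to every member of $\mathcal F$. The family $\mathcal F$ has $|\lambda|-1$ members, with independent homology classes, and they satisfy (4).

The adjacency graph of $\mathcal F$ is connected. This is clear in the first case. In the second case we may assume $i\ge2$, by symmetry. The boxes $B_{(i',j')}\in\lambda$ with $i'\le i-2$ or $j'\le j-2$ form a Young diagram. It contains $B_{(i-2,j-1)}$, which is adjacent to $D_1$, and $B_{(i-2,j)}$, which is adjacent to $D_2$. The remaining boxes of $\mathcal F$ form a row attached to $D_1$ and a column attached to $D_2$.

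Give the interior of $\Sigma$ a complete hyperbolic metric with funnels. The map $\phi$ is injective on homology and $\Sigma$ is not closed. Hence no circle of $\phi(\partial Z)$ bounds a disc, and no two are parallel. We may therefore assume that $\phi(Z)$ has geodesic boundary. Pull the metric back to $Z$, and take all closed curves to be geodesics.

**Claim.** *An essential simple arc in $Z$ that misses the curves of $\mathcal F$ is isotopic to $\alpha$, or meets $\gamma_A$ at least twice.*

The arc $\alpha$ meets $\gamma_A$ once and can be chosen to miss the curves of $\mathcal F$. Cutting along it gives a connected surface with first Betti number $|\lambda|-1$. Let $Y$ be a thin neighbourhood of the curves of $\mathcal F$, with complementary discs added. By Lemma 4.1 applied to the cut surface, $Z\setminus Y$ is a regular neighbourhood of $\partial Z\cup\alpha$. It consists of annuli and one pair of pants, and the given arc lies in the pair of pants.

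If $\alpha$ has both ends on one boundary circle, it is the only possibility. Otherwise there are two more: the arcs that follow $\alpha$, go round one of its two boundary circles, and return. Such an arc cuts off an annulus containing $\alpha$. The curve $\gamma_A$ meets $\alpha$ once. It is not peripheral, since it crosses another box curve of $\lambda$. So it must enter and leave this annulus. This proves the claim.

The geodesic $\gamma_{FC}$ is not contained in $\phi(Z)$, because its homology class is not in $\phi_*H_1(Z)$. So it meets $\phi(Z)$ in essential simple arcs. By Propositions 2.3 and 3.3(1), these arcs miss the images of the curves of $\mathcal F$, and they meet $\phi(\gamma_A)$ exactly once in total. By the claim there is exactly one arc, and after an isotopy it equals $\phi(\alpha)$.

Extend $\phi$ by sending the new band to a neighbourhood of the rest of $\gamma_{FC}$. This is possible because both bands are attached orientably. The orientation of $\phi(\gamma_C)$ is correct, since both $\phi$ and $F$ preserve its algebraic intersection with $\gamma_A$. This completes the induction.

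*Conclusion.* For the whole board we obtain an embedding $\Sigma\to\Sigma$ that is bijective on homology. By Lemma 4.1 it is isotopic to a homeomorphism $\phi_F$. The required formula extends to $\mathcal E$ by Proposition 3.3(3).

Uniqueness follows from Lemma 4.2. So does $\phi_Fh=h\phi_F$, since $F\nu=\nu F$ and $\nu\mathcal E=\mathcal E$. If $\phi_F=1$, then each $FT_{ij}$ is a shift of $T_{ij}$ by Proposition 3.3(4), and Lemma 2.1 applies. ∎

## 5. From cluster automorphisms to autoequivalences

Let $\mathcal C$ be the stable category of $\mathbb Z/n$-graded Cohen–Macaulay modules over the completion of $R$. We use the following theorem of Jensen–King–Su [JKS, §§4, 9], which builds on [GLS].

> The category $\mathcal C$ is Hom-finite and 2-Calabi–Yau. Its reachable indecomposable rigid objects correspond bijectively to the mutable cluster variables of $\mathrm{Gr}(k,n)$, with $M_I$ corresponding to the Plücker coordinate $\Delta_I$. Reachable cluster-tilting objects correspond to clusters, compatibly with mutation. The quiver of the endomorphism algebra is the mutable quiver of the cluster.

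So $\Gamma$ permutes the reachable indecomposable rigid objects. Completion and coarsening of the grading give a triangle functor $\pi\colon\mathcal D\to\mathcal C$. Stable Hom spaces have finite length, so
$$\mathrm{Hom}_{\mathcal C}(\pi X,\pi Y)=\bigoplus_m\mathrm{Hom}_{\mathcal D}(\nu^mX,Y).$$
We give the $m$-th summand degree $m$. This formula shows that lifts of an indecomposable object are unique up to powers of $\nu$.

We have $\pi T_{ij}=M_I$ for $I=[i+1,k]\cup[1-j,i-j]$, so $\pi T$ is a standard rectangles cluster. Its quiver $Q$ consists of the grid quiver of $\Lambda$ and one diagonal arrow in each square, which divides the square into two oriented triangles (compare [A]). The grid arrows have degree $0$ and the diagonal arrows have degree $1$.

Say that an autoequivalence $F$ *covers* $g\in\Gamma$ if $\pi FX\cong g(\pi X)$ whenever $\pi X$ is reachable, rigid and indecomposable.

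**Proposition 5.1.** *Every $g\in\Gamma$ is covered by an autoequivalence. The autoequivalences covering the identity are the powers of $\nu$.*

*Proof.* **Step 1: lifting mutations.** Let $U=\bigoplus U_v$ be a reachable cluster-tilting object with lifts $X_v$. Choose homogeneous arrows for its quiver, and write $|a|$ for the degree of an arrow $a$. The two exchange triangles at $v$ lift to triangles
$$X_v^*\to E_v\to X_v\to X_v^*[1],\qquad \nu X_v\to E_v'\to X_v^*\to\nu X_v[1],\tag{5}$$
where
$$E_v=\bigoplus_{c\colon z\to v}\nu^{|c|}X_z,\qquad E'_v=\bigoplus_{a\colon v\to w}\nu^{1-|a|}X_w .$$
The first triangle is defined by the arrows into $v$. Serre duality then gives a nonzero map $X_v^*\to\nu X_v[1]$. This map spans the one-dimensional space $\mathrm{Ext}^1_{\mathcal C}(U_v^*,U_v)$, so it defines the second triangle.

By induction, every reachable cluster-tilting object lifts. The map $E_v\to X_v$ is the minimal right approximation by sums of the $\nu^mX_w$ with $w\ne v$, so autoequivalences commute with lifted mutation. Consequently $F$ covers $g$ as soon as $\pi FT_v\cong g(\pi T_v)$ for all vertices $v$ of $Q$.

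**Step 2: normalizing degrees.** Now take $U_v=g(\pi T_v)$, so that $U$ has quiver $Q$. Consider a triangle $v\xrightarrow{a}w\xrightarrow{b}z\xrightarrow{c}v$ of $Q$. The arrow $b$ disappears on mutation at $v$. So, modulo the square of the radical of $\mathrm{End}(U)$, it factors through copies of $U_v^*$, and hence through copies of the composite $\pi E_v'\to\pi E_v$.

All components of this composite are radical, because $Q$ has no 2-cycles. Its component from $w$ to $z$ must therefore be irreducible. This component has degree $1-|a|-|c|$, so
$$|a|+|b|+|c|=1.$$
The triangles of $Q$ tile a disc. Replacing each $X_v$ by a suitable $\nu^{m_v}X_v$, we may thus assume that grid arrows have degree $0$ and diagonal arrows have degree $1$. Put $X=\bigoplus X_v$. Then $\mathrm{Hom}(X,\nu^mX)=0$ for $m>0$.

**Step 3: the endomorphism algebra.** By (5) and the rigidity of $U$, the sequence
$$\mathrm{Hom}(X,E_v')\to\mathrm{Hom}(X,E_v)\to\mathrm{Hom}(X,X_v)\tag{6}$$
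is exact, and its last map has simple cokernel. Only the grid arrows into $v$ contribute to the middle term. Only the diagonal arrow out of $v$, if there is one, contributes to the first term.

So $\mathrm{End}(X)$ is given by the grid quiver with one relation for each square. By Step 2, both paths around the square occur in this relation with nonzero coefficient. Rescaling the arrows gives $\mathrm{End}(X)\cong\Lambda$, respecting the vertices. Nonzero maps between indecomposable projective $\Lambda$-modules are injective, so the first map of (6) is injective.

**Step 4: vanishing of extensions.** Write $H^i=\mathrm{Hom}(X,-[i])$. We prove by descending induction on $i<0$ that $H^i(\nu^mX)=0$ for all $m\ge0$.

Apply $\nu^m$ to (5), and write the resulting triangles as $Y^*\to E\to Y$ and $\nu Y\to E'\to Y^*$. The map $H^{i+1}(Y^*)\to H^{i+1}(E)$ is injective:

* For $i=-1$, the map $H^0(E')\to H^0(Y^*)$ is onto. The composite to $H^0(E)$ is injective, by Step 3 if $m=0$ and trivially if $m>0$.
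* For $i\le-2$, we have $H^{i+1}(E')=0=H^{i+2}(\nu Y)$, so $H^{i+1}(Y^*)=0$.

Thus $H^i(E)\to H^i(Y)$ is onto. The map $E\to Y$ is radical, and $E$ is again a sum of objects $\nu^{m'}X_z$ with $m'\ge0$. Since the radical of $\mathrm{End}(U)$ is nilpotent, iterating gives $H^i(Y)=0$.

Rigidity gives $H^1(X)=0$. For $i\ge2$, Serre duality gives $H^i(X)\cong H^{2-i}(\nu X)^*=0$. So $H^i(X)=0$ for all $i\neq0$.

**Step 5: generation.** Let $\mathcal T$ be the thick subcategory generated by $X$. By (5), $\nu X_v$ is generated by $X$ and those $\nu X_w$ for which there is a nontrivial grid path from $v$ to $w$. By induction, $\nu X\in\mathcal T$.

Thus the Serre functor maps $\mathcal T$ into itself. Also $\mathcal T$ is admissible, being generated by an exceptional sequence. It is therefore a direct factor of $\mathcal D$. Since $\Lambda$ is connected, $\mathcal T=\mathcal D$.

So $X$ is a tilting object with endomorphism algebra $\Lambda$. By [R], there is an autoequivalence $F$ with $FT_v\cong X_v$ for all $v$. It covers $g$ by Step 1.

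**Step 6: the kernel.** If $F$ covers the identity, then $FT_v\cong\nu^{m_v}T_v$. The functor $F$ preserves irreducible maps in the additive category generated by the $\nu^mT$. Hence $m_v=m_w$ for each grid arrow $v\to w$. By Lemma 2.1, $F$ is a power of $\nu$. ∎

## 6. Proofs of the theorems

Say that $u=(p,q)\in G$ lies on *diagonal* $p-q\in\mathbb Z/d$. The diagonals are the orbits of translation by $\vec t$. The point $u_j$ of a rim lies on diagonal $j$.

**Lemma 6.1.** *We have $\mathrm{Cent}(h)/\langle h\rangle\cong\mathrm{Mod}(\mathcal O)$. The group $\mathrm{Cent}(h)$ is generated by $h$, by translation by $\vec x$, and, if $d\ge2$, by lifts $\psi_i$ of the standard half twists. The lift $\psi_i$ acts on walks by*
$$e_u\mapsto e_{u-\vec x}\;e_{u-\vec t}^{-1}\;e_{u-\vec y}\qquad\text{for $u$ on diagonal $i$},\tag{7}$$
*and fixes the other edges.*

*Proof.* The map $h$ has order $N=\mathrm{lcm}(k,l)$. The group it generates acts freely on edges. It acts transitively on rows and on columns, with stabilizers of orders $k/d$ and $l/d$. So the quotient is a sphere with two poles, joined by $d$ meridians $\bar e_i$, with one hole between consecutive meridians. This is $\mathcal O$.

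The group $\mathrm{Mod}(\mathcal O)$ is generated by the rotation through $2\pi/d$ and by the half twists exchanging the two holes next to each $\bar e_i$. The rotation lifts to translation by $\vec x$.

The map $h$ turns every boundary circle of $\Sigma$ by $1/N$ of a revolution, so the loops around all the holes have the same monodromy in the covering. Each half twist is supported in a disc that misses the poles and the other meridians. It therefore has a lift $\psi_i$ that commutes with $h$ and is the identity outside the preimage of the disc.

For one choice of handedness, the half twist sends $\bar e_i$ to the zigzag that runs down beside $\bar e_{i-1}$, up along $\bar e_i$, and down beside $\bar e_{i+1}$. Its lift turns by one step at each vertex, which gives (7).

By the Birman–Hilden theorem [BH, MH], the normalizer of $\langle h\rangle$ in $\mathrm{Mod}(\Sigma)$, modulo $\langle h\rangle$, is the group of liftable mapping classes of $\mathcal O$. We have shown that all generators have lifts commuting with $h$. ∎

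The autoequivalence $\langle\vec x\rangle$ covers $\rho$, and its mapping class is translation by $\vec x$.

The shift $[-1]$ covers $\tau$. Indeed, let $I=[a,a+p-1]\cup[b,b+q-1]$ with $p+q=k$. By [MS], $\tau$ sends $\Delta_I$ to $\Delta_J$, where $J=[a+p,a+k-1]\cup[b+q,b+k-1]$. The module $M_J$ is the syzygy of $M_I$. So $[-1]$ and $\tau$ agree on $\pi T$, and Step 1 above applies.

By Proposition 5.1, choose an autoequivalence $F_i$ covering $\sigma_i$.

**Lemma 6.2.** *We have $\phi_{F_i}\in\psi_i\langle h\rangle$ and $F_i\mathcal E=\mathcal E$.*

*Proof.* Suppose that the rim of $I$ has no peak on diagonal $i$. This means that $j+1\in I$ implies $j\in I$ whenever $j\equiv i$. The definition of $\sigma_i$ then gives
$$\sigma_i(\Delta_I)=\Delta_{I'},\tag{8}$$
where $I'$ is obtained by interchanging $j$ and $j+1$ for all $j\equiv i$. On the rim, each valley $u$ on diagonal $i$ is replaced by a peak at $u-\vec t$. On the associated walk, this is exactly the substitution (7).

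The peaks of a box $B_u$ lie at $\{u,u+\vec t\,\}$ or at $\{u+\vec x,u+\vec y\}$, depending on the parity of its shift. At least one of these pairs avoids diagonal $i$. Hence, up to shifts and powers of $\nu$, the object $F_iB_u$ is the rank one module with curve $\psi_i(\gamma_{B_u})$.

It follows that $\psi_i^{-1}\phi_{F_i}$ permutes the box curves and preserves each diagonal. It commutes with $h$, so on each diagonal it is translation by a multiple of $\vec t$.

The boxes on the next diagonal that are adjacent to $B_u$ are the $B_{u+s}$, where $s\in\{\vec x,-\vec y\}$ if $d\ge3$ and $s\in\{\pm\vec x,\pm\vec y\}$ if $d=2$. Since $k,l\ge3$, no nonzero translation of $G$ preserves either set. So the translations on all the diagonals agree. By Lemma 4.2, $\psi_i^{-1}\phi_{F_i}$ is a power of $h$.

For the second statement, we read off from (7) the unoriented curve $\psi_i(\gamma_{B_u})$.

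* If $u$ lies on diagonal $i$, it is the curve of $B_{u-\vec t}$.
* Otherwise it is the walk through the corners of the shape formed by $B_u$ and those of $B_{u-\vec x},B_{u-\vec y}$ that lie on diagonal $i$.

This shape is a box, a domino or, when $d=2$, an L-shape. Boxes and dominoes are rectangles.

For the L-shape, $B_{u-\vec y}$ is adjacent to $B_u\#B_{u-\vec x}$ by (2). The nonzero map identifies their generators of degree $u+\vec x$, so this edge cancels in the class of the cone. The L-shaped curve is the resolution of their crossing in which that edge cancels. By Proposition 3.3(3) and (4), the rank one module of the L-shape is $(B_u\#B_{u-\vec x})\#B_{u-\vec y}$.

Thus $F_i\mathcal E\subset\mathcal E$. Conversely, $F_i\mathcal E$ is closed under $\#$, shifts and $\nu^{\pm1}$. It contains all boxes on diagonal $i$ and all the shapes above. Removing the added boxes by taking cones shows that it contains every box. ∎

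**Proof of Theorem B.** Let $\mathcal H$ be the group generated by $[1]$, $\nu$, $\langle\vec x\rangle$ and the $F_i$. It preserves $\mathcal E$. Proposition 4.3 therefore gives
$$\phi_{FF'}=\phi_F\,\phi_{F'}\qquad\text{for all }F\in\mathrm{DPic}(\Lambda),\ F'\in\mathcal H .$$
By Lemmas 6.1 and 6.2, $\phi$ maps $\mathcal H$ onto $\mathrm{Cent}(h)$.

Given any $F$, we have $\phi_F\in\mathrm{Cent}(h)$, so we can choose $F'\in\mathcal H$ with $\phi_{FF'}=1$. Then $FF'$ is a shift, and hence $F\in\mathcal H$. So $\mathrm{DPic}(\Lambda)=\mathcal H$, and $\phi$ is a surjective homomorphism onto $\mathrm{Cent}(h)$ with kernel $\langle[1]\rangle$.

Each generator of $\mathcal H$ covers an element of $\Gamma$, so covering defines a homomorphism $\mathrm{DPic}(\Lambda)\to\Gamma$. By Proposition 5.1, it is onto with kernel $\langle\nu\rangle$. ∎

**Proof of Theorem A.** The preceding proof shows that $\rho$, $\tau$ and the $\sigma_i$ generate $\Gamma$, that $\tau$ is central, and that
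$$\Gamma/\langle\tau\rangle\cong\mathrm{Cent}(h)/\langle h\rangle\cong\mathrm{Mod}(\mathcal O).$$
Under this isomorphism, $\rho$ goes to the rotation and the $\sigma_i$ go to the standard half twists.

A power $\nu^m$ is a shift exactly when $h^m=1$, that is, when $N\mid m$. Since $N\vec t=(n/d)\vec c$, we have $\nu^N=[-2n/d]$. Hence $\tau$ has order $2n/d$. Also $\rho^n=1$, and $[-2]=\langle k\vec x\rangle$ gives $\tau^2=\rho^k$.

The relations of $\mathbf B$ hold in $\Gamma$ by [F], apart from the spherical relation for $n=2k$, which we now check. The element
$$\beta=\sigma_1\cdots\sigma_{k-1}\sigma_{k-1}\cdots\sigma_1=\rho\,\sigma_{k-1}\cdots\sigma_1$$
is trivial in $\mathrm{Mod}(\mathcal O)$, so it lies in $\langle\tau\rangle\cong\mathbb Z/4$. Take $I=\{1\}\cup[k+1,2k-1]$. Repeated use of (8) gives $\sigma_{k-1}\cdots\sigma_1(\Delta_I)=\Delta_{I-1}$, so $\beta$ fixes $\Delta_I$. The element $\tau^2=\rho^k$ does not fix $\Delta_I$. Hence $\beta=1$.

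Let $\Gamma_1$ be the group presented in Theorem A. We have a surjection $\Gamma_1\to\Gamma$. In $\Gamma_1$ we have $\tau^{2n/d}=\rho^{kn/d}=1$, so the surjection is injective on $\langle\tau\rangle$. On the quotients by $\langle\tau\rangle$, it is the isomorphism
$$\mathbf B/\langle\rho^k,\rho^n\rangle=\mathbf B/\langle\rho^d\rangle\longrightarrow\mathrm{Mod}(\mathcal O)$$
of (1). Therefore $\Gamma_1\cong\Gamma$. ∎

For $\mathrm{Gr}(3,6)$, $\mathrm{Gr}(3,7)$ and $\mathrm{Gr}(3,8)$, Theorem A gives groups of orders $24$, $14$ and $16$. These agree with the known groups of types $D_4$, $E_6$ and $E_8$ [ASS].
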